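\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On the Optimal Competitive Ratio of Blind Scheduling\\ in Multiserver Queues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A scheduling policy is blind, or nonclairvoyant, if it learns the service time of a customer only when that customer departs. For the total sojourn time (flow time) of $n$ customers at one server, the optimal competitive ratio of randomized blind policies is $\Theta(\log n)$. With $s$ identical servers, the order of this ratio has been unknown for more than 20 years: the lower bound is $\Omega(\log(n/s))$, and the upper bound, due to Becchetti and Leonardi, is $O(\log n\cdot\log(n/s))$. In this paper, we close the gap. We construct a blind policy whose competitive ratio is $O(\log(n/s))$, uniformly in $s$ and $n\geq 2s$, without faster or additional servers. Hence, with two or more servers, blind policies attain the same order of competitive ratio as the best online policies that know all service times on arrival. The proof couples the queue with a nested family of loss systems, which discard customers at random thresholds and are also cleared whenever they have left enough capacity unused.
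\end{abstract}

\section{Introduction}

In this paper, we ask how well a multiserver queue can be scheduled when nothing is known about service times. There are $s$ identical servers and $n$ customers, whose arrival times and service times are arbitrary. Preemption is allowed, and the goal is to minimize the total sojourn time. A policy is judged by its competitive ratio, i.e., by the worst-case ratio of its expected cost to the cost of the best schedule in hindsight.

Two neighboring problems are well understood. When service times are revealed on arrival, the shortest-remaining-processing-time (SRPT) policy is optimal for $s=1$ \cite{schrage}. For $s\geq2$ its competitive ratio is $\Theta(\log(n/s))$, and no online policy has a ratio of smaller order \cite{LR}. When service times are hidden but $s=1$, the randomized multilevel feedback (RMLF) policy of \cite{KP} has ratio $O(\log n)$ \cite{BL}, which is also best possible \cite{MPT}. Thus, having several servers costs one logarithm, and being blind costs one logarithm.

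When both features are present, the known guarantee pays for the product. Becchetti and Leonardi \cite{BL} prove that RMLF has ratio $O(\log n\cdot\log\min\{n/s,\Delta\})$, where $\Delta$ is the ratio of the longest to the shortest service time. Recent papers continue to record this as the best bound for any blind policy \cite{little,borrow,late}. The lower bound has remained $\Omega(\log(n/s))$, so that even for two servers the answer could lie anywhere between $\log n$ and $\log^2 n$.

\medskip
\noindent\textbf{What do we show?} We prove that the two losses do not multiply. We define a blind policy, \emph{clearing multilevel feedback} (CMLF), and show that its competitive ratio is $O(1+\log(1+n/s))$, with an absolute constant. This determines the order of the optimal ratio for all $n$ and $s$. The policy does not know $n$, and it never shares a server between customers. In full generality, the guarantee contains an additive constant that can be made arbitrarily small. That constant disappears if a lower bound on service times is known, as is assumed for RMLF, or if arrival times are distinct.

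\medskip
\noindent\textbf{Where does the difficulty lie?} A multilevel policy sorts customers into levels by their attained service, and it prefers low levels. Its analysis first bounds the unfinished work at each level, and then converts work into a number of customers. Consider a level whose service threshold is $x$. A multiserver queue is not work-conserving, so this level may fall behind the optimal schedule by an amount of work of order $sx$. On the other hand, random thresholds only ensure that a waiting customer has remaining work of order $x/\log n$. The two estimates together allow $s\log n$ excess customers at each of about $\log(n/s)$ levels.

Dong and Ibrahim \cite{DI} also meet the lack of work conservation in a different problem, namely SRPT in overloaded queues with abandonment. They couple the queue with a loss system in which customers below a threshold have preemptive priority, and they combine that comparison with the capacity constraint. We use one loss system for each level. Whereas \cite{DI} relates the two systems through a matching of customers, we build the policy so that the loss systems run inside it. This leaves us free to choose whom they lose. Each level is cleared every time its loss system has left capacity of order $sx/\log(n/s)$ unused, and the lag in work then has this smaller order (Proposition \ref{prop:loss}).

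Clearing has a price, because it interrupts customers who may be almost finished. We resume such customers in last-come-first-served order, each after an independent exponential delay that is measured in available capacity. We show that their number is then also controlled by their remaining work, up to an error of order $s$ per level (Lemma \ref{lm:level}). The clearing rule and this resumption rule are the new ingredients.

\medskip
\noindent\textbf{Literature review.} Motwani et al.\ \cite{MPT} initiate the competitive analysis of blind policies. For one server, they prove lower bounds of $\Omega(n^{1/3})$ for deterministic policies and $\Omega(\log n)$ for randomized policies. Kalyanasundaram and Pruhs \cite{KP} introduce RMLF, and we borrow their thresholds with truncated exponential offsets. The work closest to ours is \cite{BL}. Bansal et al.\ \cite{BKZ} remove the lower bound on service times from single-server RMLF by choosing the scale adaptively, and they apply the result to the $GI/GI/1$ queue in heavy traffic.

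For known service times, comparisons of unfinished work below a threshold appear in Leonardi and Raz \cite{LR} and, for the $M/GI/s$ queue, in Grosof et al.\ \cite{GSH}. Our Lemma \ref{lm:H} is in the spirit of the bounds for non-idling schedules in Phillips et al.\ \cite{PSTW}.

Stronger guarantees are available when the scheduler is given some help. Examples are faster servers \cite{speed,CGKK}, partial information about service times at a single server \cite{little,borrow,late}, and Poisson arrivals with a known service-time distribution \cite{SGH}. We assume none of these.

\medskip
\noindent\textbf{Paper organization.} Section \ref{model} defines the model and the policy. Section \ref{analysis} introduces the loss systems, proves the comparison on which everything rests, and states the main theorem. Section \ref{compare} compares CMLF with other policies, and section \ref{conc} concludes. The remaining proofs are in the appendix.

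\section{Modeling Setup: The Blind $s$-Server Queue}\label{model}

We first fix the model and the benchmark, and then describe the policy.

\subsection{Model Description}

An instance consists of customers $j=1,\dots,n$, with arrival times $0\leq r_1\leq\dots\leq r_n$ and service times $p_j>0$. There are $s$ servers of unit speed. A customer uses at most one server at a time, and her service may be interrupted and resumed on any server at no cost. She departs at the time $C_j$ at which her attained service reaches $p_j$, and she is \emph{present} during $[r_j,C_j)$. We write
\[
P=\sum_{j=1}^n p_j\qquad\text{and}\qquad F=\sum_{j=1}^n(C_j-r_j)
\]
for the total work and the total sojourn time. A policy is \emph{non-idling} if a customer waits only when all servers are busy.

A \emph{blind} policy observes arrivals and departures as they occur, and has no other information about the instance. It may be randomized. The instance is fixed before the random choices are made, i.e., the adversary is oblivious, as in \cite{BL}. Let $F^*$ be the least total sojourn time over all schedules. A policy is \emph{$c$-competitive} on a class of instances if there is a constant $b$ such that $\E[F]\leq cF^*+b$ on that class.

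Our benchmark is the \emph{pooled queue}, in which the same customers are served under SRPT by one server of speed $s$. Let $J(t)$ be the set of customers present in the pooled queue at time $t$, and let $F^{\circ}=\int_0^\infty|J(t)|\,dt$. The fast server can imitate any $s$-server schedule by dividing its capacity, and SRPT is optimal for a single server \cite{schrage}. Therefore,
\begin{equation}\label{eq:bench}
\max\{P,F^{\circ}\}\leq F^*.
\end{equation}

\subsection{Clearing Multilevel Feedback}\label{policy}

The policy has one parameter, $\varepsilon>0$. For $i\in\mathbb Z$ and $j\geq1$, define
\[
u_i=\varepsilon2^i,\qquad \Lambda_j=1+2\ln(1+j/s),\qquad \Lambda=\Lambda_n.
\]
Only the analysis uses $\Lambda$. Let $\xi_{j,i}$ and $\xi'_{j,i}$ be independent exponential random variables with mean 1. The \emph{thresholds} and the \emph{delays} are
\[
\theta_{j,i}=u_i\bigl(2\Lambda_j-\min\{\xi_{j,i},\Lambda_j\}\bigr)\qquad\text{and}\qquad D_{j,i}=su_{i-1}\,\xi'_{j,i}.
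\]
With probability one,
\begin{equation}\label{eq:theta}
u_i\leq\theta_{j,i}<2\Lambda_ju_i\leq\theta_{j,i+1}.
\end{equation}

Let $a_j(t)$ be the service attained by customer $j$ by time $t$ under CMLF. Each customer who is present has a level in $\mathbb Z$, and customer $j$ starts at level $-j$. Let $X_i(t)$ be the number of customers at levels at most $i$, and let
\[
V_i(t)=\int_0^t(s-X_i(v))^+\,dv.
\]
A customer moves from level $i$ to level $i+1$ in one of two ways.
\begin{itemize}
\item \textbf{Threshold.} An unfinished customer $j$ at level $i$ moves when $a_j$ reaches $\theta_{j,i}$.
\item \textbf{Clearing.} Level $i$ is cleared at the first times at which $V_i$ reaches $su_i,2su_i,3su_i,\dots$. At a clearing, all customers at level $i$ move.
\end{itemize}
A customer $j$ at level $i$ is called \emph{interrupted} if she came from level $i-1$ through a clearing and still has $a_j<\theta_{j,i-1}$.

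At each time, servers are assigned level by level, starting from the lowest. Within level $i$, there are two passes.
\begin{itemize}
\item \textbf{First pass.} The interrupted customers are scanned, starting with the one who entered level $i$ last, with ties broken by index. Each has a \emph{credit}, which is zero when she enters level $i$. It grows at a rate equal to the number of servers that are still unassigned when she is scanned. Customer $j$ receives a server if one is unassigned and her credit is at least $D_{j,i}$.
\item \textbf{Second pass.} The servers that remain are given to the customers of level $i$ who do not yet have one, interrupted or not, in increasing order of index.
\end{itemize}
When events coincide, departures are processed first, then moves (level by level, from the lowest), and then arrivals. All processes are right-continuous.

The policy is well defined. Levels below $-n$ are always empty, and nobody leaves level $i$ for a higher level before time $u_i$. Thus, a bounded time interval involves finitely many occupied levels and finitely many changes of assignment. Also, $V_{-j}(t)=st$ until customer $j$ arrives, so level $-j$ need not be tracked before then. The policy is blind, and the second pass makes it non-idling.

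\section{Competitive Analysis}\label{analysis}

The unfinished work of the whole queue is too coarse a quantity for our purpose, since a few long customers can dominate it. We therefore compare the pooled queue with a family of loss systems, one for each scale.

\subsection{A Nested Family of Loss Systems}

Let \emph{system $L_i$} consist of the levels at most $i$. It sees the same arrivals as the original queue, and it \emph{loses} a customer when she moves to level $i+1$ or starts above level $i$. A lost customer never returns. Since low levels have preemptive priority, system $L_i$ uses exactly $\min\{X_i(t),s\}$ servers at time $t$, so that $V_i$ is its cumulative unused capacity. For the same reason, its evolution is determined by the instance and the variables $\theta_{j,k}$ and $D_{j,k}$ with $k\leq i$.

We will use three properties of the clearing rule.
\begin{enumerate}
\item[(C1)] If level $i$ is cleared at time $v$, then $X_i(v-)<s$. In particular, a clearing moves fewer than $s$ customers.
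\item[(C2)] Between consecutive clearings of level $i$, $V_i$ increases by exactly $su_i$. In particular, they are at least $u_i$ time units apart.
\item[(C3)] If level $i$ is not cleared in $(v,w)$, then $V_i(w)-V_i(v)\leq su_i$.
\end{enumerate}
For (C1), note that $V_i$ reaches a new value at $v$, and that $X_i$ is constant just before $v$. The other two properties are immediate from the definition.

Let $U_i(t)$ be the total remaining work, under CMLF, of the customers who are in system $L_i$ at time $t$ but not in $J(t)$. These are customers whom the pooled queue has already finished. The thresholds of level $i$ have order up to $\Lambda u_i$, and the point of the next proposition is that its first term has no factor $\Lambda$.

\begin{proposition}\label{prop:loss}
With probability one, for all $i\in\mathbb Z$ and $t\geq0$,
\begin{equation}\label{eq:loss}
U_i(t)\leq4su_i+\sum_{j\in J(t)}a_j(t)\,\one\bigl(a_j(t)\leq4\Lambda u_i\bigr).
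\end{equation}
Consequently, for every finite set $\mathcal K$ of levels,
\begin{equation}\label{eq:losssum}
\sum_{i\in\mathcal K}\frac{U_i(t)}{u_i}\leq4s|\mathcal K|+8\Lambda|J(t)|.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $i\geq-n$, since otherwise $U_i(t)=0$. Write $a_j=a_j(t)$ and $J=J(t)$. We trace the clearings backward in time. Set $t_{i+1}=t$. For $k=i,i-1,\dots,-n$, let $t_k$ be the last clearing time of level $k$ in $[0,t_{k+1}]$, with $t_k=0$ if there is none. Let $\tau=t_{-n}$ and $I=\{j:\tau\leq r_j\leq t\}$.

We claim that system $L_k$ contains only customers of $I$ throughout $[t_k,t]$, for $-n\leq k\leq i$. At time $t_k$, level $k$ contains only customers who arrived at time $t_k\geq\tau$. The lower levels are empty if $k=-n$. If $k>-n$, they contain only customers of $I$ by induction, because $t_{k-1}\leq t_k$. After time $t_k$, only new arrivals enter $L_k$. This proves the claim.

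Let $b_j$ be the sum, over $-n\leq k\leq i$, of the service that customer $j$ receives during $[t_k,t_{k+1})$ while she is in system $L_k$. By the claim, $b_j=0$ for $j\notin I$. By (C3),
\begin{equation}\label{eq:b}
\sum_{j\in I}b_j=\sum_{k=-n}^{i}\Bigl(s(t_{k+1}-t_k)-\bigl(V_k(t_{k+1})-V_k(t_k)\bigr)\Bigr)\geq s(t-\tau)-2su_i.
\end{equation}
Moreover, $b_j\leq a_j$, and $b_j\leq\theta_{j,i}\leq2\Lambda u_i$ because all of this service is received at levels at most $i$.

We now apply the capacity constraint to each queue. The customers of $I$ receive no service before $\tau$, and the pooled queue finishes those of $I\setminus J$ by time $t$. Hence,
\[
\sum_{j\in I}a_j\leq s(t-\tau)\qquad\text{and}\qquad\sum_{j\in I\setminus J}p_j\leq s(t-\tau).
\]
Subtracting \eqref{eq:b} from each inequality gives
\begin{equation}\label{eq:two}
\sum_{j\in I}(a_j-b_j)\leq2su_i\qquad\text{and}\qquad\sum_{j\in I\setminus J}(p_j-b_j)\leq2su_i+\sum_{j\in I\cap J}b_j.
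\end{equation}
By the claim with $k=i$, the left side of the second inequality is at least $U_i(t)$. If $a_j>4\Lambda u_i$, then $a_j>2b_j$. Thus, in all cases,
\[
b_j\leq(a_j-b_j)+a_j\one(a_j\leq4\Lambda u_i).
\]
Summing over $I\cap J$ and using both parts of \eqref{eq:two} proves \eqref{eq:loss}.

Finally, for $a>0$, the numbers $a/u_i$ that do not exceed $4\Lambda$ form a geometric sequence with sum at most $8\Lambda$. This gives \eqref{eq:losssum}.
\end{proof}

\subsection{Performance of CMLF}

Proposition \ref{prop:loss} bounds work, measured at level $i$ in units of $u_i$. The random thresholds and delays convert it into a bound on the number of customers, and lead to our main result.

\begin{theorem}\label{thm:main}
For every $s\geq1$, every $\varepsilon>0$, and every instance with $n$ customers, the total sojourn time under CMLF satisfies
\[
\E[F]\leq10^4\bigl(1+2\ln(1+n/s)\bigr)\max\{P,F^{\circ}\}+4\varepsilon.
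\]
In particular, by \eqref{eq:bench}, $\E[F]\leq10^4\Lambda F^*+4\varepsilon$.
\end{theorem}

We prove Theorem \ref{thm:main} in Appendix \ref{app:main}, without trying to optimize the constant. The term $4\varepsilon$ is present only because the policy has to choose a time scale. It can be removed whenever some information about that scale is available before the first decision.

\begin{corollary}\label{cor:strict}
In each of the following settings, there is a blind policy with $\E[F]\leq(10^4\Lambda+4)F^*$ on every instance.
\begin{enumerate}
\item[(a)] A positive lower bound on the service times is known.
\item[(b)] At most $s$ customers arrive at time $r_1$, as is the case when arrival times are distinct.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to run CMLF with a nonrandom $\varepsilon\leq P$. In (a), let $\varepsilon$ be the known lower bound. In (b), serve everybody until the first time $t_0$ at which more than $s$ customers are present. If there is no such time, then $F=P$. Otherwise $t_0>r_1$, and we let $\varepsilon\in(0,P]$ be the work done by time $t_0$. This number depends only on the instance. CMLF with this parameter would have produced the same schedule before $t_0$, so the scheduler can reconstruct its state from the observed history and follow it from then on.
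\end{proof}

\section{Comparison to Other Policies}\label{compare}

We now place Theorem \ref{thm:main} against what other policies can achieve, first without and then with service-time information.

\subsection{Blind Policies}

Let $c(n,s)$ be the infimum of the numbers $c$ for which some randomized blind policy is $c$-competitive on the instances with $s$ servers and at most $n$ customers. The order of the following lower bound is known from \cite{MPT} for $s=1$ and from \cite{LR} for $s\geq2$. To cover all $s$ and additive constants in one statement, we write out the construction of \cite{MPT} for $s$ servers in Appendix \ref{app:lower}.

\begin{proposition}\label{prop:lower}
If $K\geq e^9$ is an integer and $n\geq2sK^2$, then $c(n,s)\geq(\ln K)/100$.
\end{proposition}

A single long customer shows that $c(n,s)\geq1$. For large $n/s$, we apply Proposition \ref{prop:lower} with $K=\lfloor\sqrt{n/(2s)}\rfloor$. Together with Theorem \ref{thm:main}, this settles the order of the optimal ratio.

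\begin{corollary}\label{cor:tight}
Uniformly in $n\geq1$ and $s\geq1$,
\[
c(n,s)=\Theta\bigl(1+\log(1+n/s)\bigr),
\]
and CMLF attains this order.
\end{corollary}

\subsection{The Value of Service-Time Information}

Leonardi and Raz \cite{LR} prove that, for $s\geq2$, every randomized online policy has competitive ratio $\Omega(\log(n/s))$, even if it learns each service time on arrival, and that SRPT attains this order. By Corollary \ref{cor:tight}, service-time information therefore improves the optimal competitive ratio, as a function of $n$ and $s\geq2$, by at most a constant factor. With one server, the same information lowers the ratio from order $\log n$ to 1. This comparison concerns worst cases. On a particular instance, SRPT may still be much better than CMLF.

\section{Conclusions}\label{conc}

We have shown that the optimal competitive ratio of randomized blind scheduling for total sojourn time on $s$ identical servers is $\Theta(\log(n/s))$ for $n\geq2s$, which removes a factor $\log n$ from the bound of \cite{BL}. The improvement comes from running a nested family of loss systems inside the queue, and clearing each level according to the capacity that its loss system leaves unused. Our proof relies on this rule, and it does not determine the competitive ratio of RMLF itself on several servers.

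\appendix

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

We first bound the expected number of customers at one level and one time. We then restrict the times at which customers can wait, and sum over levels. The instance is fixed throughout.

\subsection{The Number of Customers at One Level}

We will need to compare two sums over a random range which is not a stopping time. The following standard exponential-supermartingale argument does this for all ranges at once.

\begin{lemma}\label{lm:max}
Let $A_k\in\{0,1\}$ and $Y_k\in[0,s]$, $k=1,\dots,N$, be adapted to a filtration $(\mathcal F_k)$. Set $\alpha_k=\E[A_k\mid\mathcal F_{k-1}]$ and $\nu_k=\E[Y_k\mid\mathcal F_{k-1}]$. Suppose that, for constants $\gamma,\beta\geq0$, almost surely
\[
\sum_{k\leq m}\alpha_k\leq\gamma\sum_{k\leq m}\nu_k+\beta s\qquad\text{for all }m\leq N.
\]
Then there is a random variable $\Xi\geq0$ with $\E[\Xi]\leq(4\gamma+2\beta+1)s$ such that, almost surely,
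\[
\sum_{k\leq m}A_k\leq4\gamma\sum_{k\leq m}Y_k+\Xi\qquad\text{for all }m\leq N.
\]
\end{lemma}

\begin{proof}
For $x\in[0,1]$, we have $e^x\leq1+2x$ and $e^{-x}\leq1-x/2$. Hence,
\[
\exp\Bigl(\sum_{k\leq m}(A_k-2\alpha_k)\Bigr)\qquad\text{and}\qquad\exp\Bigl(\frac1{2s}\sum_{k\leq m}(\nu_k-2Y_k)\Bigr)
\]
are nonnegative supermartingales that start at 1. Let $\Gamma_1$ and $\Gamma_2$ be the maxima, over $0\leq m\leq N$, of $\sum_{k\leq m}(A_k-2\alpha_k)$ and $\sum_{k\leq m}(\nu_k-2Y_k)$. The maximal inequality for nonnegative supermartingales gives $\PP(\Gamma_1\geq x)\leq e^{-x}$ and $\PP(\Gamma_2\geq2sx)\leq e^{-x}$. Thus, $\E[\Gamma_1]\leq1$ and $\E[\Gamma_2]\leq2s$. For every $m$,
\[
\sum_{k\leq m}A_k\leq2\gamma\sum_{k\leq m}\nu_k+2\beta s+\Gamma_1\leq4\gamma\sum_{k\leq m}Y_k+2\gamma\Gamma_2+2\beta s+\Gamma_1,
\]
so we can take $\Xi=2\gamma\Gamma_2+2\beta s+\Gamma_1$.
\end{proof}

Let $N_i(t)$ be the number of customers at level $i$ at time $t$, and let $N_i^J(t)$ be the number of those who belong to $J(t)$.

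\begin{lemma}\label{lm:level}
For all $i\in\mathbb Z$ and $t\geq0$,
\[
\E[N_i(t)]\leq91s+12|J(t)|+144\,\frac{\E[U_i(t)]}{u_i}+120\Lambda\,\E[N_i^J(t)].
\]
\end{lemma}

\begin{proof}
Write $u=u_{i-1}$. We will construct random variables $\Xi,\Xi'\geq0$, with $\E[\Xi]\leq15s$ and $\E[\Xi']\leq73s$, such that
\begin{equation}\label{eq:goal}
N_i(t)\leq3s+12|J(t)|+72\,\frac{U_i(t)}{u}+120\Lambda N_i^J(t)+\Xi+\Xi'.
\end{equation}
The lemma follows by taking expectations. If $X_i(t)\leq s$, then \eqref{eq:goal} is trivial, so it needs to be checked only on sample paths with $X_i(t)>s$. The variables $\Xi$ and $\Xi'$ will be defined on the whole probability space, and we never condition on this event.

On a path with $X_i(t)>s$, let $h$ be the $s$-th smallest index in system $L_i$ at time $t$. Call customer $j$ \emph{recent} if $j>h$ and $r_j\leq t$. A recent customer $j$ starts at level $-j<-h\leq i$. Throughout $[r_j,t]$, system $L_i$ contains $s$ customers with smaller indices than hers. Therefore, she is not served in the second pass of level $i$ by time $t$, since that would require all of those $s$ customers to be in service too. By (C1), level $i$ is not cleared during $(r_j,t]$. Service at lower levels, or in the first pass of level $i$, does not take her beyond $\theta_{j,i-1}<\theta_{j,i}$. We conclude that
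\begin{equation}\label{eq:recent}
\text{a recent customer $j$ has $a_j(t)\leq\theta_{j,i-1}$ and is not lost by system $L_i$ by time $t$.}
\end{equation}

At most $s$ customers at level $i$ are not recent. A recent customer at level $i$ either has $a_j(t)=\theta_{j,i-1}$ or is interrupted. We count the first kind in Step I, and the second kind in Steps II--IV.

\medskip
\textbf{Step I. Customers at their thresholds.} For each $j$ with $r_j\leq t$, let
\[
A_j=\one(p_j>\theta_{j,i-1})\qquad\text{and}\qquad Y_j=\one(p_j>\theta_{j,i-1}+u).
\]
These pairs are independent across $j$. With $y=2\Lambda_j-p_j/u$, the two events are that $\min\{\xi_{j,i-1},\Lambda_j\}$ exceeds $y$ and $y+1$, respectively. If $y+1<\Lambda_j$, then
\[
\E[A_j]=e^{-y^+}\leq e\cdot e^{-(y+1)^+}=e\,\E[Y_j].
\]
Otherwise, $\E[A_j]\leq e^{-(\Lambda_j-1)}=(1+j/s)^{-2}$. Since $\sum_{j\geq1}(1+j/s)^{-2}\leq s$, Lemma \ref{lm:max} applies with $\gamma=3$ and $\beta=1$ to these customers, taken in decreasing order of index. It provides $\Xi$ with $\E[\Xi]\leq15s$.

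The recent customers form an initial segment in this order. One who is present with $a_j(t)=\theta_{j,i-1}$ has $A_j=1$. By \eqref{eq:recent}, one with $Y_j=1$ is in system $L_i$ at time $t$ with remaining work greater than $u$, and there are at most $|J(t)|+U_i(t)/u$ such customers. Hence, the number of recent customers at level $i$ with $a_j(t)=\theta_{j,i-1}$ is at most
\begin{equation}\label{eq:stepI}
12\bigl(|J(t)|+U_i(t)/u\bigr)+\Xi.
\end{equation}

\medskip
\textbf{Step II. An auxiliary system for the interrupted customers.} Condition on all thresholds and delays of levels at most $i-1$. This fixes the evolution of system $L_{i-1}$. In particular, it fixes the customers who enter level $i$ as interrupted customers by time $t$. List them in the scanning order of the first pass, and relabel them $k=1,\dots,N$. Their entry times $\sigma_1\geq\dots\geq\sigma_N$ are clearing times of level $i-1$. If the $k$-th listed customer has original index $j$, set
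\[
q_k=\min\{p_j,\theta_{j,i-1}\}-a_j(\sigma_k)>0\qquad\text{and}\qquad D_k=D_{j,i}.
\]
Under the conditioning, the numbers $\sigma_k$ and $q_k$ are fixed, and the $D_k$ are independent and exponential with mean $su$. Let $\mathcal F_k$ be generated by $D_1,\dots,D_k$.

The auxiliary system runs only the first pass, and it is never cleared. Formally, let $c_1(v)=(s-X_{i-1}(v))^+$ for $v\in[0,t]$. Given $c_k$, customer $k$ is served at time $v\geq\sigma_k$ if and only if $c_k(v)\geq1$, $\int_{\sigma_k}^vc_k\geq D_k$, and she has received less than $q_k$ since time $\sigma_k$. Then let
\[
c_{k+1}(v)=c_k(v)-\one(\text{customer $k$ is served at time $v$}).
\]
Let $R_k$ be the part of $q_k$ that is unserved at time $t$. Reusing the letters of Lemma \ref{lm:max}, define
\[
A_k=\one(R_k>0),\qquad Y_k=\min\{R_k/u,\,s\},\qquad \Omega_k=\int_{\sigma_k}^tc_k(v)\,dv,\qquad z_k=e^{-\Omega_k/(su)},
\]
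and let $\alpha_k$ and $\nu_k$ be the conditional means of $A_k$ and $Y_k$ given $\mathcal F_{k-1}$. The function $c_k$ is $\mathcal F_{k-1}$-measurable, and $z_k$ is the conditional probability that the credit of customer $k$ has not reached $D_k$ by time $t$.

\medskip
\textbf{Step III. Estimates in the auxiliary system.} Let $\kappa_k=e^{-1}$ if $\sigma_{k+1}<\sigma_k$, and $\kappa_k=1$ otherwise. We show that
\begin{align}
\alpha_k&\leq e\,(\nu_k+z_k),&&1\leq k\leq N,\label{eq:alpha}\\
z_{k+1}&\leq\kappa_k\,(z_k+2\nu_k/s),&&1\leq k<N.\label{eq:z}
\end{align}
Condition on $\mathcal F_{k-1}$. For $d\geq0$, let $T(d)$ be the Lebesgue measure of the set of $v\in[\sigma_k,t]$ with $c_k(v)\geq1$ and $\int_{\sigma_k}^vc_k\geq d$. Then $R_k=(q_k-T(D_k))^+$. The credit grows at a rate between 1 and $s$ when $c_k\geq1$, and is constant otherwise. Hence $T(d)=0$ for $d\geq\Omega_k$, and
\begin{equation}\label{eq:slope}
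\frac{d'-d}{s}\leq T(d)-T(d')\leq d'-d\qquad\text{for }0\leq d\leq d'\leq\Omega_k.
\end{equation}

To prove \eqref{eq:alpha}, let $d_0=\inf\{d\geq0:T(d)<q_k\}$. Since $T$ is continuous and nonincreasing, $T(d_0)\leq q_k$ and $\alpha_k=e^{-d_0/(su)}$. If $d_0+su>\Omega_k$, then $\alpha_k\leq ez_k$. Otherwise, \eqref{eq:slope} shows that $D_k\geq d_0+su$ implies $T(D_k)\leq q_k-u$, and hence $Y_k\geq1$. This event has probability $\alpha_k/e$, so $\alpha_k\leq e\nu_k$.

To prove \eqref{eq:z}, let $w=(\Omega_k-q_k)^+$ and $g=(\Omega_k-w)/(su)$. Suppose that $0<x<\min\{g,1\}$ and $D_k\geq w+sux$. By \eqref{eq:slope},
\[
T(D_k)\leq\Omega_k-w-sux\leq q_k-sux,
\]
and therefore $Y_k/s\geq x$. Integrating over $x$ gives
\begin{equation}\label{eq:nu}
\frac{\nu_k}{s}\geq e^{-w/(su)}\bigl(1-e^{-\min\{g,1\}}\bigr)\geq\frac12e^{-w/(su)}\bigl(1-e^{-g}\bigr)=\frac12\bigl(e^{-w/(su)}-z_k\bigr).
\end{equation}
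Customer $k$ receives at most $\min\{q_k,\Omega_k\}$ units of service, so $\int_{\sigma_k}^tc_{k+1}\geq w$. None of the customers $1,\dots,k$ is served before $\sigma_k$, so $c_{k+1}=c_1$ on $[\sigma_{k+1},\sigma_k)$. By (C2),
\[
\Omega_{k+1}\geq w+V_{i-1}(\sigma_k)-V_{i-1}(\sigma_{k+1})\geq w+su\,\one(\sigma_{k+1}<\sigma_k).
\]
Thus $z_{k+1}\leq\kappa_ke^{-w/(su)}$, and \eqref{eq:nu} yields \eqref{eq:z}.

Iterating \eqref{eq:z}, and using $z_1\leq1$, we obtain
\[
z_k\leq\kappa_1\cdots\kappa_{k-1}+\frac2s\sum_{l<k}\nu_l\,\kappa_l\cdots\kappa_{k-1},
\]
where an empty product equals 1. By (C1), fewer than $s$ listed customers share any one entry time. Hence, for every $l$,
\[
\sum_{k=l}^N\kappa_l\cdots\kappa_{k-1}\leq s(1+e^{-1}+e^{-2}+\cdots)\leq2s.
\]
It follows that $\sum_{k\leq m}z_k\leq2s+4\sum_{k\leq m}\nu_k$ for all $m\leq N$. By \eqref{eq:alpha},
\[
\sum_{k\leq m}\alpha_k\leq15\sum_{k\leq m}\nu_k+6s.
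\]
Lemma \ref{lm:max}, applied under the conditioning of Step II, provides $\Xi'\geq0$ with $\E[\Xi']\leq73s$ and
\begin{equation}\label{eq:stepIII}
\sum_{k\leq m}A_k\leq60\sum_{k\leq m}Y_k+\Xi'\qquad\text{for all }m\leq N.
\end{equation}

\medskip
\textbf{Step IV. Return to the original queue.} On a path with $X_i(t)>s$, let $m^*\geq0$ be the largest $m\leq N$ such that the first $m$ listed customers are all recent. Up to time $t$, these customers are neither served in the second pass of level $i$ nor cleared from it. In the first pass, the service of a customer depends only on $c_1$, on her own data, and on the customers scanned before her. By induction on $k\leq m^*$, customer $k$ is therefore served during $[\sigma_k,t]$ exactly as in the auxiliary system.

Thus, for $k\leq m^*$, we have $R_k>0$ if and only if customer $k$ is an interrupted customer of level $i$ at time $t$. In that case, $R_k$ is at most her remaining work, and $R_k\leq2\Lambda u$ by \eqref{eq:theta}. We use the first bound for customers outside $J(t)$, and the second for customers in $J(t)$. Then \eqref{eq:stepIII} shows that the number of interrupted customers at time $t$ among the first $m^*$ is at most
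\begin{equation}\label{eq:stepIV}
60\bigl(U_i(t)/u+2\Lambda N_i^J(t)\bigr)+\Xi'.
\end{equation}

It remains to count the recent customers further down the list, if $m^*<N$. Let $j'$ be the original index of listed customer $m^*+1$, and let $\sigma$ be her entry time. She is not recent, so $j'\leq h$. Every recent customer listed after her arrived at or after $r_{j'}$, and so entered level $i$ at a clearing time of level $i-1$ in $[r_{j'},\sigma]$.

During $[r_{j'},\sigma)$, customer $j'$ passes through finitely many levels $l\leq i-1$. Level $l$ is not cleared in the interior of her stay there. By (C3), $V_l$ increases by at most $su_l$ during that stay, and so does $V_{i-1}$, because $X_{i-1}\geq X_l$. Summing over these finitely many levels,
\[
V_{i-1}(\sigma)-V_{i-1}(r_{j'})<2su.
\]
By (C2), level $i-1$ is cleared at most twice in $[r_{j'},\sigma]$. By (C1), at most $2s$ recent customers are listed after position $m^*$.

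Adding these $2s$ customers and the at most $s$ customers who are not recent to \eqref{eq:stepI} and \eqref{eq:stepIV} proves \eqref{eq:goal}.
\end{proof}

\subsection{The Times at Which Customers Wait}

Lemma \ref{lm:level} holds at a fixed time, and it contains a term of order $s$. We can afford to integrate this term only over a set of length $O(P/s)$, and that set must not depend on the random choices. A comparison with an infinite-server queue supplies such a set. For a set of times, $|\cdot|$ denotes Lebesgue measure.

\begin{lemma}\label{lm:H}
There is a set $H\subset[0,\infty)$, depending only on the instance, with $|H|\leq4P/s$, such that under any non-idling policy, for almost every $t\notin H$, no customer waits at time $t$.
\end{lemma}

\begin{proof}
Let $M(t)$ be the number of $j$ with $r_j\leq t<r_j+2p_j$, i.e., the number in system with infinitely many servers of speed $1/2$. Then $\int_0^\infty M=2P$. Define
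\[
Z(t)=\max_{0\leq v\leq t}\int_v^t\bigl(M(w)-s/2\bigr)\,dw\qquad\text{and}\qquad H=\{t:Z(t)>0\}.
\]
The function $Z$ is continuous and piecewise linear, and it vanishes at 0 and for large $t$. Its derivative is $M-s/2$ almost everywhere on $H$, and 0 almost everywhere off $H$. Thus $\int_H(M-s/2)=0$, which gives $|H|\leq4P/s$. If $t>0$ and $t\notin H$, then $M(t-)\leq s/2$. It therefore suffices to show that, for $t\notin H$, every customer who is present at time $t$ is counted by $M(t)$.

Suppose instead that customer $j$ is present at time $t\geq r_j+2p_j$. Let $B$ be the set of times at which all servers are busy, and let $\phi(v)=2|B\cap[v,t]|-(t-v)$. Customer $j$ has waited for more than half of $[r_j,t]$, so $\phi(r_j)>0$. Let $v$ maximize $\phi$ on $[0,t]$, so that $\phi(v)>0$.

If customer $k$ is present at time $v$, then $\phi(r_k)\leq\phi(v)$ gives $|B\cap[r_k,v]|\leq(v-r_k)/2$. She has thus attained at least $(v-r_k)/2$ by time $v$, and her remaining work is at most $(r_k+2p_k-v)/2$. Her service during $[v,t]$ is consequently at most $|[r_k,r_k+2p_k)\cap[v,t]|$. The same bound holds for a customer who arrives in $(v,t]$, whose service is at most $\min\{p_k,t-r_k\}$. Summing over customers,
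\[
\int_v^tM(w)\,dw\geq s|B\cap[v,t]|>\frac s2(t-v).
\]
Hence $t\in H$, which completes the proof.
\end{proof}

\subsection{Summing over Levels}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n\leq s$, then nobody waits and $F=P$. Assume that $n>s$, so that $\Lambda>2$. Let $i_0$ be the largest integer and $i_1$ the smallest integer such that
\[
u_{i_0}\leq\frac{Ps}{2\Lambda n^2}\qquad\text{and}\qquad u_{i_1}\geq\frac Ps.
\]
Then $i_0<i_1$ and $u_{i_1}/u_{i_0}<8\Lambda n^2/s^2$. Since $\log_2\Lambda\leq\Lambda-1$ and $2\log_2(n/s)\leq\frac32(\Lambda-1)$,
\begin{equation}\label{eq:K}
i_1-i_0\leq3+\tfrac52(\Lambda-1)\leq3\Lambda.
\end{equation}
The total waiting time is $F-P$. We split it according to the level at which the waiting takes place.

\medskip
\textbf{Levels at most $i_0$.} A customer at one of these levels waits only when system $L_{i_0}$ uses all $s$ servers. The total service given in that system is at most $\sum_j\theta_{j,i_0}\leq2\Lambda nu_{i_0}$. Such times therefore have measure at most $2\Lambda nu_{i_0}/s\leq P/n$, and the total waiting time at these levels is at most $P$.

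\medskip
\textbf{Levels above $i_1$.} We count the customers at these levels at a time $t$. At most $s$ customers have $p_j\geq P/s$. The number of customers who start above level $i_1$ is at most
\[
(-i_1)^+\leq2^{-i_1}=\varepsilon/u_{i_1}\leq\varepsilon s/P.
\]
Any other customer $j$ at these levels has $p_j<P/s\leq\theta_{j,i_1}$, so she left level $i_1$ through a clearing. All servers are busy for a total time of at most $P/s$, so $t-r_j\leq p_j+P/s<2u_{i_1}$. That clearing thus took place in $(t-2u_{i_1},t]$. By (C1) and (C2), there are at most $2s$ such customers. By Lemma \ref{lm:H}, the total waiting time at these levels is at most
\[
|H|\,(3s+\varepsilon s/P)\leq12P+4\varepsilon.
\]

\medskip
\textbf{Levels in $(i_0,i_1]$.} We sum Lemma \ref{lm:level} over these levels, and use \eqref{eq:losssum}, \eqref{eq:K}, and $\sum_iN_i^J(t)\leq|J(t)|$. For every $t$,
\begin{align*}
\sum_{i_0<i\leq i_1}\E[N_i(t)]&\leq3\Lambda\bigl(91s+12|J(t)|\bigr)+144\bigl(12\Lambda s+8\Lambda|J(t)|\bigr)+120\Lambda|J(t)|\\
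&=2001\Lambda s+1308\Lambda|J(t)|.
\end{align*}
The set $H$ is not random. By Lemma \ref{lm:H} and Tonelli's theorem, the expected total waiting time at these levels is at most
\[
\int_H\bigl(2001\Lambda s+1308\Lambda|J(t)|\bigr)\,dt\leq8004\Lambda P+1308\Lambda F^{\circ}.
\]

\medskip
Adding the total service time $P$ to the three contributions, we obtain
\[
\E[F]\leq14P+8004\Lambda P+1308\Lambda F^{\circ}+4\varepsilon\leq10^4\Lambda\max\{P,F^{\circ}\}+4\varepsilon.\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:lower}}\label{app:lower}

\begin{proof}
Let
\[
k=sK,\qquad y=\tfrac13\ln K\geq3,\qquad d=\tfrac12kye^{-y}=\tfrac12sK^{2/3}y,\qquad T=(k-d)/s.
\]
Then $y\leq K/2\leq T\leq K$. Consider the following random instance. At time 0, $k$ customers arrive, with independent exponential service times of mean 1. At each of the times $T,T+1,\dots,T+K^2-1$, a further $s$ customers arrive, with service time 1. There are at most $2sK^2\leq n$ customers.

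Fix a blind policy. For an initial customer $j$, let $x_j$ be the service that she would attain by time $T$ if her service time were infinite. By blindness, $x_j$ is independent of $p_j$, and she actually attains $\min\{p_j,x_j\}$, which has mean $\E[1-e^{-x_j}]$. The capacity constraint gives $\sum_j\E[e^{-x_j}]\geq k-sT=d$. Let $G$ be the number of initial customers with remaining work at least 1 at time $T$. Then $\E[G]=\sum_j\E[e^{-x_j-1}]\geq d/e$.

For $0\leq v<K^2$, at least $sv$ customers arrive during $[T,T+v]$. Among them and the $G$ customers above, at most $sv$ depart by time $T+v$. Hence, at least $G$ customers are present throughout $[T,T+K^2)$, and
\[
\E[F]\geq\frac{K^2d}{e}=\frac{y}{2e}\,sK^{8/3}.
\]

Next, we construct a schedule in hindsight. The total work $W$ of the initial customers with $p_j\leq y$ has mean $k(1-(1+y)e^{-y})\leq sT-d$ and variance at most $2k$. If $W\leq sT$, then all of these customers can be finished by time $T$, by the wrap-around rule of \cite{McN}, because $y\leq T$. Otherwise, we allow all $k$ customers to remain. By Chebyshev's inequality, the expected number of initial customers left at time $T$ is at most
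\[
ke^{-y}+k\cdot\frac{2k}{d^2}=sK^{2/3}+\frac{8K^{2/3}}{y^2}\leq2sK^{2/3}.
\]
During $[T,T+K^2)$, we serve the later customers on arrival. Afterward, we finish the initial customers without idling, so that customer $j$ stays for at most $p_j+s^{-1}\sum_{l\leq k}p_l$ further time units. The three periods give
\[
\E[F^*]\leq kT+K^2\bigl(s+2sK^{2/3}\bigr)+k(1+K)\leq6sK^{8/3}.
\]

Multiplying all arrival and service times by $\eta>0$ multiplies both bounds by $\eta$. If the policy satisfies $\E[F]\leq cF^*+b$ on every instance with at most $n$ customers, then averaging over the dilated instances and letting $\eta\to\infty$ gives $c\geq y/(12e)\geq(\ln K)/100$.
\end{proof}

\end{document}
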